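\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention*}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\et}{{\textnormal{\'et}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Wr}{\operatorname{Wr}}
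\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title[Birational maps of small entropy]{Birational maps of small entropy in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective variety of dimension $d$ over an algebraically closed field of positive characteristic.
We prove that if the first dynamical degree of $f$ is less than $1+\delta_d$, where $\delta_d>0$ depends only on $d$, then $f$ has a positive-dimensional factor whose iterates have bounded degrees.
In particular, the fibration theorem of Gizatullin and Diller--Favre for parabolic surface maps holds in every dimension in positive characteristic.

We deduce that:
(1) every birational map of zero entropy over a finite field has a rational first integral;
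(2) a Cremona transformation over $\mathbf{Q}$ has zero entropy if and only if, modulo almost every prime, it has a first integral on each periodic subvariety;
(3) the Jordan blocks of an automorphism of zero entropy on $\ell$-adic cohomology have size bounded in terms of the dimension alone.
\end{abstract}

\maketitle

\section{Introduction}

The numerical side of algebraic dynamics with zero entropy is by now well developed.
After the work of Keeler \cite{Kee00} and Dinh--Lin--Oguiso--Zhang \cite{DLOZ22}, optimal polynomial bounds for degree growth have been obtained in all characteristics, by Hu--Jiang \cite{HJ26} for automorphisms and by Hu \cite{Hu26} for rational maps.
In this article we study, in positive characteristic, the geometric structure behind slow growth and its effect on \'etale cohomology.

Let $X$ be a projective variety of dimension $d\geq 1$, $H$ an ample divisor on $X$, and $f$ a dominant rational self-map of $X$.
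The degrees and the dynamical degrees of $f$ are
\[
\deg(f^n)\coloneqq (f^n)^*H\cdot H^{d-1},\qquad
\lambda_i(f)\coloneqq\lim_{n\to\infty}\big((f^n)^*H^i\cdot H^{d-i}\big)^{1/n},
\]
where the intersections are computed on the graph of $f^n$.
We say that $f$ is of {\it zero entropy} if $\lambda_1(f)=1$, and {\it bounded} if the sequence $\deg(f^n)$ is bounded.
A {\it factor} of $(X,f)$ is a pair $(Y,g)$ together with a dominant rational map $\pi\colon X\dashrightarrow Y$ such that $\pi\circ f=g\circ\pi$.

\subsection{Invariant fibrations of maps of small entropy}

By Gizatullin \cite{Giz80} and Diller--Favre \cite{DF01}, an unbounded birational surface map of zero entropy preserves a fibration over a curve; see \cite{CGL21} for positive characteristic.
The proofs depend on the classification of surfaces.
Our main result applies in any dimension, and it only requires the entropy to be small.

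\begin{theorem}
\label{thm:A}
For every $d\geq1$ there is a constant $\delta_d>0$ with the following property.
Let $X$ be a projective variety of dimension $d$ over an algebraically closed field of positive characteristic, and let $f$ be a dominant rational self-map of $X$ with $\lambda_1(f)<1+\delta_d$.
Then $f$ is birational, and $(X,f)$ has a bounded factor $(Y,g)$ with $\dim Y>0$.
\end{theorem}

If $\dim Y=d$, then $f$ itself is bounded. This gives the following.

\begin{corollary}
\label{cor:fibration}
In positive characteristic, an unbounded birational map of zero entropy has a factor $(Y,g)$ with $0<\dim Y<d$.
More precisely, a dominant rational self-map without such a factor is either bounded or satisfies $\lambda_1(f)\geq1+\delta_d$.
\end{corollary}

\begin{remark}
Averaging $H$ over a long segment of its orbit gives an almost invariant polarization, but one of uncontrolled volume.
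We rescale it until its Seshadri constant at the generic point is about $1$.
The rescaled class is no longer integral, and we replace its missing sections by Frobenius direct images of its multiples, which are vector bundles of bounded slope.
Their determinants, which we call Frobenius Wronskians, lead to a dichotomy.
Either some section has abnormally high multiplicity at the generic point, and then $f$ preserves a fibration, or a zero estimate shows that the diagonal action of $f$ on some power $X^r$ has an invariant function.
Neither resolution of singularities nor the minimal model program is used.
The constant $\delta_d$ is effective but extremely small.
\end{remark}

\begin{remark}
Several ingredients have well-known models.
The passage from a gap between multiplicities to a fibration goes back to Ein--K\"uchle--Lazarsfeld \cite{EKL95} and Hwang--Keum \cite{HK03}; see also Ambro--Ito \cite{AI20}.
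These works differentiate sections with respect to parameters, which requires characteristic zero, and Lemma~\ref{lemma:curve} is our substitute.
Separation of Frobenius jets was studied by Musta\c{t}\u{a}--Schwede \cite{MS14}.
The zero estimate follows the scheme of Masser--W\"ustholz \cite{MW81} and Philippon \cite{Phi86}.
The link between invariant functions on $X^r$ and bounded factors is known from the model theory of difference fields \cite{CH08,BMS24}.
\end{remark}

\subsection{First integrals over finite fields}

A {\it first integral} of $f$ is a nonconstant rational function $\varphi$ with $\varphi\circ f=\varphi$.
Bellon--Viallet \cite{BV99} proposed zero entropy as a test for integrability, while Roberts--Vivaldi \cite{RV03} proposed to detect first integrals through reductions to finite fields.
A map of zero entropy need not have a first integral, as the translation $x\mapsto x+1$ in characteristic zero shows.
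On the other hand, Joshi--Roffelsen \cite{JR25,JR26} found that certain discrete Painlev\'e equations acquire integrals over finite fields.
We show that this is a general phenomenon, and that it characterizes zero entropy.

\begin{definition}
Let $f$ be a birational self-map of a normal projective variety $X$, and fix a dense open subset $U$ on which $f$ is an open immersion.
A subvariety $Z$ is {\it periodic} if the forward orbit of its generic point stays in $U$ and is periodic.
In that case an iterate of $f$ induces a birational {\it return map} on $Z$.
We call $f$ {\it hereditarily integrable} if the return map on every periodic subvariety of positive dimension has a first integral.
\end{definition}

\begin{theorem}
\label{thm:B}
Let $f$ be a birational self-map of a normal projective variety $X$ of dimension $d\geq 1$ over $\ol{\bF}_p$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item If $\lambda_1(f)<1+\delta_d$, then $f$ has a first integral.
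\item For any choice of $U$, the map $f$ is of zero entropy if and only if it is hereditarily integrable.
\item If $f$ is of zero entropy, then every periodic closed point lies on a periodic curve on which an iterate of $f$ is the identity.
\end{enumerate}
\end{theorem}

For an automorphism, assertion (3) applies to every closed point of $X$.
Assertion (2) yields a criterion in characteristic zero.

\begin{corollary}
\label{cor:reduction}
Let $f$ be a birational self-map of $\bP^d$ over $\bQ$. Then the following statements are equivalent.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item $f$ is of zero entropy.
\item The reduction of $f$ to $\ol\bF_p$ is hereditarily integrable for all but finitely many primes $p$.
\item The reduction of $f$ to $\ol\bF_p$ is hereditarily integrable for infinitely many primes $p$.
\end{enumerate}
\end{corollary}

\subsection{Jordan blocks on \'etale cohomology}

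An automorphism $f$ of $X$ is of zero entropy exactly when it acts quasi-unipotently on the N\'eron--Severi space $\N^1(X)_\bQ$.
Over the complex numbers, Hodge theory then bounds the Jordan blocks of $f^*$ on the whole cohomology of a smooth $X$; see \cite{DLOZ22} and \cite[Corollary~1.5]{HJ26}.
The positivity used there is not available for \'etale cohomology in positive characteristic.
The eigenvalues can still be controlled, as in Esnault--Srinivas \cite{ES13} and Truong \cite{Tru16}, but traces do not detect Jordan blocks.
For abelian varieties, Hu \cite{Hu22} bounded the Jordan blocks by means of endomorphism algebras.
Theorem~\ref{thm:B} allows us to treat arbitrary varieties.

Denote by $\tau(d,i)$ the coefficient of $t^i$ in $(1+t+t^2)^d$.

\begin{theorem}
\label{thm:C}
Let $f$ be an automorphism of zero entropy of a projective variety $X$ of dimension $d$, possibly singular, over an algebraically closed field of characteristic $p>0$. Let $\ell\neq p$ be a prime.
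Then $f^*$ is quasi-unipotent on $H^i_{\et}(X,\bQ_\ell)$, and its Jordan blocks have size at most $\tau(d,i)$.
\end{theorem}

\begin{remark}
To our knowledge, no bound depending only on $d$ was previously known in positive characteristic.
Ours is sharp for $i=1$ and for $d\leq2$.
In general it falls short of the bound $\lfloor i(2d-i)/2\rfloor+1$, which holds for smooth complex varieties and for abelian varieties.
For instance, $\tau(d,2)=d(d+1)/2$, whereas one expects $2d-1$.
\end{remark}

\begin{convention*}
In \S\S\ref{sec:prelim}--\ref{sec:A}, $X$ is a normal projective variety of dimension $d\geq 1$ over an algebraically closed field $\bk$ of characteristic $p>0$, and $f$ is a birational self-map of $X$.
We write $K\coloneqq\bk(X)$ and $\sigma\coloneqq f^*\in\Aut(K/\bk)$.
We fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\bk$, and put $W_\Omega\coloneqq W\otimes_\bk\Omega$ for a $\bk$-vector space $W$.
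A point $x\in X(\Omega)$ is {\it generic} if $\trdeg_\bk\bk(x)=d$, and similarly for powers of $X$.
Generic points are conjugate under $\Aut(\Omega/\bk)$.
At such a point, every element of $K^*$ is a unit and every $f^m$ is a local isomorphism.
We write $\ord_x$ for the order of vanishing at $x$.
\end{convention*}

\section{Linear systems and Frobenius Wronskians}
\label{sec:prelim}

\subsection{Degrees}
We refer to \cite{Dang20,Tru20} for the following facts.
The $\lambda_i(f)$ and the boundedness of $f$ are birational invariants, and they can be computed with any nef and big divisor.
The $\lambda_i$ are log-concave, so that $\lambda_i\leq\lambda_1^i$.
If $A$ is nef and $M$ is nef and big, then by Siu's inequality the class
\begin{equation}
\label{eq:Siu}
d\,\frac{A\cdot M^{d-1}}{M^d}\,M-A
\end{equation}
is pseudo-effective.

We take $H$ to be a hyperplane section in a projective embedding of $X$, and let $V\subset H^0(X,H)\subset K$ be the span of $1$ and the affine coordinates.

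\begin{lemma}
\label{lemma:degree}
Let $m\in\bZ$ and $b\coloneqq\deg(f^m)$. There is $u\in K^*$ with $u\,\sigma^m(V)\subset H^0(X,bH)$.
If $f^m$ is regular at a given closed point $x_0$, we may arrange that these sections have no common zero at $x_0$.
\end{lemma}

\begin{proof}
The linear system without fixed components defining $f^m$ consists of Weil divisors of degree $b$.
Choose a member $E$, avoiding $x_0$ if $x_0$ is given, and let $v_0\in V$ correspond to it.
Then $\sigma^m(V/v_0)\subset H^0(X,E)$.
A general linear projection $\pi\colon X\to\bP^d$ is finite and satisfies $\pi(x_0)\notin\pi(E)$.
The divisor $\pi^*\pi_*E\geq E$ is cut out by a section $s$ of $bH$, and we take $u=s/\sigma^m(v_0)$.
\end{proof}

\begin{lemma}
\label{lemma:factor}
Let $F=\bk(\varphi_1,\dots,\varphi_s)\neq\bk$ be a subfield of $K$ with $\sigma(F)=F$, and let $(Y,g)$ be the corresponding factor.
Suppose that each $\sigma^n(\varphi_i)$ is a quotient of two elements of $H^0(X,b_nH)$.
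Then $\deg(g^n)=O(b_n)$.
In particular, one always has $\lambda_1(g)\leq\lambda_1(f)$.
\end{lemma}

\begin{proof}
Take for $Y$ the image of $\pi=(\varphi_i)\colon X\dashrightarrow(\bP^1)^s$, polarized by $\mathcal O(1,\dots,1)$, and let $e=\dim Y$.
Let $A_n$ be the nef pullback of this polarization under $\pi\circ f^n$, on a suitable model.
Then $sb_nH-A_n$ is linearly equivalent to an effective divisor, so
\[
A_n\cdot A_0^{e-1}\cdot H^{d-e}\leq sb_n\,(A_0^{e-1}\cdot H^{d-e+1}).
\]
The left-hand side is $\deg(g^n)$ times the $H$-degree of the generic fiber of $\pi$.
By Lemma~\ref{lemma:degree}, we may always take $b_n=O(\deg(f^n))$.
\end{proof}

\subsection{Seshadri constants}
A finite-dimensional subspace $W\subset K$ is {\it birational} if it maps $X$ birationally onto a projective variety $X_W$.
We then denote by $\varepsilon(W)$ the Seshadri constant of $\mathcal O(1)$ on $(X_W)_\Omega$ at a generic point $x$, that is, the infimum of $\deg\Gamma/\operatorname{mult}_x\Gamma$ over irreducible curves $\Gamma\ni x$.
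We say that $W$ {\it separates $s$-jets} if $W_\Omega\to\mathcal O_x/\mathfrak m_x^{s+1}$ is surjective.
Write $W^n$ for the span of the $n$-fold products of elements of $W$.
We use the following standard facts, whose proofs in \cite[\S5.1]{Laz04} are characteristic-free.
\begin{enumerate}[label=(\alph*)]
\item If $W$ separates $s$-jets, then $\varepsilon(W)\geq s$. If $0<s<\varepsilon(W)$, then $W^n$ separates $\lceil ns\rceil$-jets for all large $n$.
\item Every subvariety $Y$ of $(X_W)_\Omega$ through $x$ satisfies $\deg Y\geq\varepsilon(W)^{\dim Y}$.
\item If $s>\varepsilon(W)$, there is an irreducible curve through $x$ along which all $u\in W_\Omega$ with $\ord_xu\geq s$ vanish.
\end{enumerate}

Fix a separating transcendence basis $z=(z_1,\dots,z_d)$ of $K$ with $z_i\in V$.
At a generic point $x$, the $z_i-z_i(x)$ are local coordinates.
Let $\mathfrak m_x^{[h]}$ be the ideal generated by their $h$-th powers, so that $\mathfrak m_x^{dh}\subset\mathfrak m_x^{[h]}\subset\mathfrak m_x^h$.
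The next lemma is the usual collision of a grid of fat points (cf.~\cite{Eva05}).

\begin{lemma}
\label{lemma:collision}
Let $W\subset K$ be finite-dimensional and $l,h\geq1$. Let $x$ and $(x_1,\dots,x_{l^d})$ be generic points of $X$ and $X^{l^d}$, respectively. Then
\[
\operatorname{rank}\Big(W_\Omega\to\bigoplus_i\mathcal O_{x_i}/\mathfrak m_{x_i}^{[h]}\Big)\geq\operatorname{rank}\Big(W_\Omega\to\mathcal O_x/\mathfrak m_x^{[lh]}\Big).
\]
\end{lemma}

\begin{proof}
Put $\zeta=z-z(x)$, and choose distinct $c_1,\dots,c_l\in\Omega$.
The quotient of $\Omega[[t,\zeta]]$ by the $d$ elements $\prod_{i=1}^l(\zeta_j-c_it)^h$ is a finite free $\Omega[[t]]$-module receiving a map from $W_\Omega$.
Its special fiber is $\mathcal O_x/\mathfrak m_x^{[lh]}$.
Its generic fiber is the sum of the rings $\mathcal O_y/\mathfrak m_y^{[h]}$ over $l^d$ points $y\in X(\Omega((t)))$.
The rank can only increase when we pass from the special to the generic fiber, and then from this tuple of points to a generic tuple.
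\end{proof}

\subsection{Frobenius Wronskians}
Let $q>1$ be a power of $p$, and set $N\coloneqq q^d$.
The monomials $z^\gamma$ with $0\leq\gamma_i<q$ form a basis of $K$ over its subfield $K^q$ of $q$-th powers.
Let $j(u)\in(K^q)^{\oplus N}$ be the coordinate vector of $u\in K$, and define
\[
\Wr(u_1,\dots,u_N)\coloneqq\det\big(j(u_1),\dots,j(u_N)\big).
\]
We extend both maps $\Omega$-linearly in each argument.
For a subspace $W\subset K$, let $\Wr(W)$ be the span of the Wronskians of its elements.

Let $x$ be generic. Every $\varphi\in(K^q)_\Omega$ satisfies $\varphi-\varphi(x)\in\mathfrak m_x^{[q]}$.
Hence $j(u)(x)\in\Omega^N$ is the coordinate vector of the class of $u$ in $\mathcal O_x/\mathfrak m_x^{[q]}$.

\begin{lemma}
\label{lemma:jets}
Let $x$ be a generic point and $u\in K_\Omega$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item If a square matrix with entries in $(K^q)_\Omega$ has corank $c$ at $x$, then its determinant has order at least $qc$ at $x$. The same holds on powers of $X$.
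\item Every entry of $j(u)$ has order at least $\ord_xu-dq$ at $x$.
\item If $\ord_xu\leq q/2$, then multiplication by $u$ on $\mathcal O_x/\mathfrak m_x^{[q]}$ has rank at least $2^{-d}N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After row operations over $\Omega$, there are $c$ rows vanishing at $x$. Their entries lie in $\mathfrak m_x^{[q]}$.

(2) Put $\zeta=z-z(x)$. The assertion is clear from the power series of $u$ if we use the basis $\zeta^\gamma$, and this differs from the basis $z^\gamma$ by an invertible matrix over $\Omega$.

(3) Order the monomials in $\zeta$ by degree and then lexicographically, and let $\zeta^\alpha$ be the least monomial of $u$.
For $0\leq\gamma_i<q-\alpha_i$, the classes of $u\zeta^\gamma$ have the distinct least monomials $\zeta^{\alpha+\gamma}$.
So the rank is at least $\prod_i(q-\alpha_i)\geq(q/2)^d$.
\end{proof}

Write $dz\coloneqq dz_1\wedge\dots\wedge dz_d$.
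The following is a form of the known formula for the determinant of a Frobenius direct image (cf.~\cite{Sun08}).

\begin{lemma}
\label{lemma:intrinsic}
Let $\eta_i=u_i(dz)^{\otimes a}$, $1\leq i\leq N$, be rational pluricanonical forms. Then the form
\[
\Wr(u_1,\dots,u_N)\,(dz)^{\otimes(Na+N(q-1)/2)}
\]
does not depend on the separating transcendence basis $z$.
\end{lemma}

\begin{proof}
Multiplication by $g\in K$ is $K^q$-linear, and its determinant is the norm $g^N$. So
\begin{equation}
\label{eq:scaling}
\Wr(gu_1,\dots,gu_N)=g^N\Wr(u_1,\dots,u_N).
\end{equation}
Let $z'$ be another separating transcendence basis, with Jacobian matrix $J=\partial z'/\partial z$.
It remains to show that the determinant of the $z'^\gamma$ in the basis $z^\gamma$ is $(\det J)^{N(q-1)/2}$.
We compute it in
\[
K\otimes_{K^q}K=K[\xi_1,\dots,\xi_d]/(\xi_1^q,\dots,\xi_d^q),\qquad\xi_i\coloneqq1\otimes z_i-z_i\otimes1.
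\]
The bases $1\otimes z^\gamma$ and $\xi^\gamma$ differ by a unitriangular matrix, and likewise for $z'$.
Since $\xi'\equiv J\xi$ modulo $(\xi)^2$, the determinant in question is that of the natural action of $J\in\mathrm{GL}_d$ on $K[\xi]/(\xi_i^q)$.
This is a character of $\mathrm{GL}_d$, hence a power of $\det$.
Evaluating on scalar matrices gives the exponent $\frac1d\sum_\gamma|\gamma|=N(q-1)/2$.
\end{proof}

\begin{lemma}
\label{lemma:tensor}
Let $v_i,w_i$, $1\leq i\leq N^2$, be vectors of $N$ indeterminates each.
Then $\det(v_i\otimes w_i)_i$ is an $\bF_p$-linear combination of products of $N$ maximal minors of $(v_i)_i$ and $N$ maximal minors of $(w_i)_i$.
\end{lemma}

\begin{proof}
Let $B_v\subset\bF_p[v]$ and $B_w\subset\bF_p[w]$ be the spans of the products of $N$ maximal minors.
Group the rows into $N$ blocks according to the first tensor index.
Laplace expansion along these blocks shows that the determinant lies in $\bF_p[v]\otimes B_w$.
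By symmetry it lies in $B_v\otimes\bF_p[w]$, and hence in the intersection $B_v\otimes B_w$.
\end{proof}

\section{An almost invariant graded algebra}
\label{sec:algebra}

For subspaces $W,W'\subset K$, we write $W\preceq W'$ if $gW\subset W'$ for some $g\in K^*$.
Multiplication by $g$ does not change orders at generic points.
The essential feature of the next proposition is that its numerical constants are independent of $X$, $f$, $p$ and $n_0$.

\begin{proposition}
\label{prop:algebra}
Let $n_0\geq1$. Suppose that $\lambda_1(f^{\pm1})<2^{1/n_0}$ and that the degrees $\deg(f^m)$, $m\in\bZ$, are unbounded.
Then there are finite-dimensional subspaces $S_D\subset K$, $D\geq1$, with $S_DS_{D'}\subset S_{D+D'}$, all consisting of regular functions on one smooth dense open set $X_0\subset X$, such that for all sufficiently large $D$:
\begin{enumerate}[label=\emph{(S\arabic*)}]
\item $S_D$ is birational and separates $\lfloor D/3\rfloor$-jets;
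\item $\varepsilon(S_D)\leq25dD$;
\item $\sigma^m(S_D)\preceq S_{5D}$ for $|m|\leq n_0$;
\item $\Wr(S_D)\preceq S_{2ND}$ whenever $q\leq D$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1. Averaging.}
Consider functions $L$ on the set of all normalized divisorial valuations $\nu$ of $K/\bk$, with the action $(\sigma L)(\nu)=L(\nu\circ\sigma)$.
Examples are $\dv(u)\colon\nu\mapsto\nu(u)$ for $u\in K^*$, and
\[
H(\nu)\coloneqq-\min_{v\in V}\nu(v)\geq0,\qquad\kappa(\nu)\coloneqq\nu(dz).
\]
Here $\nu(dz)$ is computed on any normal model on which $\nu$ is a prime divisor.
We have $\sigma^m\kappa=\kappa+\dv(J_m)$, where $\sigma^m(dz)=J_m\,dz$.
By Lemma~\ref{lemma:degree}, there are $u_i\in K^*$ with $\sigma^iH\leq\deg(f^i)H+\dv(u_i)$.

Choose a rational $\theta\in(0,1)$ with $\theta\lambda_1(f^{\pm1})<1$ and $\theta^{-n_0}\leq2$, and put $L\coloneqq\sum_{|i|\leq I}\theta^{|i|}\sigma^iH$.
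For $|m|\leq n_0$, we have
\[
\sigma^mL\leq2L+2\sum_{I<|i|\leq I+n_0}\theta^{|i|}\big(\deg(f^i)H+\dv(u_i)\big).
\]
For large $I$, the total coefficient of $H$ in the last term is at most $1$.
After multiplying $L$ by a positive integer, we may thus assume that $L$ is integer-valued, that $L\geq H$, and that
\begin{equation}
\label{eq:almost}
\sigma^mL\leq3L+\dv(w_m)\quad\text{with }w_m\in K^*,\text{ for }|m|\leq n_0.
\end{equation}

{\it Step 2. Adjoint systems.}
For integers $a,b\geq0$, set
\[
R_{a,b}\coloneqq\{u\in K^*:\dv(u)+a\kappa+bL\geq0\}\cup\{0\}.
\]
These spaces increase with $b$, and $R_{a,b}R_{a',b'}\subset R_{a+a',b+b'}$.
We have $V\subset R_{0,1}$.
We also have $1\in R_{1,2d}$, since each $dz_i$ has a pole of order at most $2H(\nu)$ along $\nu$.
Denote by a subscript $X$ the restriction to prime divisors of $X$, so that $\kappa_X=K_X$.
Choose $c_0$ such that $c_0H-K_X$ and $c_0H-L_X$ are linearly equivalent to effective divisors. Then
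\begin{equation}
\label{eq:finite}
R_{a,b}\subset H^0(X,aK_X+bL_X)\preceq H^0(X,c_0(a+b)H).
\end{equation}
Moreover,
\begin{equation}
\label{eq:Wr}
\Wr(R_{a,b})\subset R_{Na+N(q-1)/2,\,Nb}.
\end{equation}
Indeed, to check this at $\nu$, Lemma~\ref{lemma:intrinsic} allows us to use \'etale coordinates $z'$ at the generic point of $\nu$.
Then the $z'^\gamma$ form a basis of $\mathcal O_\nu$ over $\mathcal O_\nu^q$, so Wronskians of regular forms are regular.
The pole is accounted for by \eqref{eq:scaling}.

{\it Step 3. Normalization.}
For real $t>0$, define
\[
\psi(t)\coloneqq\sup\Big\{\frac{\varepsilon(R_{a,b})}{a+tb}:R_{a,b}\text{ is birational}\Big\}.
\]
By \eqref{eq:finite} and fact (b), we have $\varepsilon(R_{a,b})=O(a+b)$, so $\psi(t)$ is finite.
It is continuous, since $\psi(t)\geq\psi(t')\geq(t/t')\psi(t)$ for $t'\geq t$.
Taking $(a,b)=(0,1)$ shows that $\psi(t)\to\infty$ as $t\to0$.
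We claim that $\psi(t)=1$ for some $t$.

Otherwise $\psi(t)>1$ for all $t$.
Letting $t\to\infty$, we find pairs $(a,b)$ with $\varepsilon(R_{a,b})\geq a$ and $b/a\to0$.
Fix any $m\in\bZ$. Let $M$ be the nef divisor defined by $\sigma^m(R_{a,b})$ on a suitable model, and let $A=(f^m)^*H$.
By fact (b) and \eqref{eq:finite},
\[
M^d\geq a^d,\qquad A\cdot M^{d-1}\leq(c_0(a+b))^{d-1}H^d.
\]
Since $\sigma^m(R_{a,b})\preceq H^0(X,aK_X+b(\sigma^mL)_X)$, we also have
\[
M\cdot H^{d-1}\leq\big(aK_X+b(\sigma^mL)_X\big)\cdot H^{d-1}.
\]
Intersect \eqref{eq:Siu} with $H^{d-1}$ and let $b/a\to0$.
We get $\deg(f^m)\leq d\,c_0^{d-1}(H^d)(K_X\cdot H^{d-1})$ for all $m$, contrary to the assumption. This proves the claim.

{\it Step 4. The algebra.}
Fix $t$ with $\psi(t)=1$, and a pair $(a_1,b_1)$ with $\varepsilon(R_{a_1,b_1})>(a_1+tb_1)/2$.
Taking multiples of this pair and using fact (a), we see that
\begin{equation}
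\label{eq:sep}
\text{for all large }s,\text{ some }R_{a,b}\text{ with }a+tb\leq2s\text{ separates }s\text{-jets}.
\end{equation}
Apply this with $s=dq$ for one large $q$. Then $\Wr(R_{a,b})\neq0$.
So \eqref{eq:Wr} gives $R_{a_0,b_0}\neq0$ with $a_0\geq Nq/4$ and $tb_0\leq2dqN$.
Put $c\coloneqq24d/t$, so that $b_0\leq ca_0/3$.
Taking powers and using $1\in R_{1,2d}$, we obtain
\begin{equation}
\label{eq:pad}
R_{D,\lfloor cD/2\rfloor}\neq0\quad\text{for all large }D.
\end{equation}

Define $S_D\coloneqq R_{D,\lfloor cD\rfloor}$, and let $X_0$ be the smooth locus of $X$ minus the supports of $K_X$ and $L_X$.
By \eqref{eq:pad}, we have $V\preceq S_D$ for large $D$, so $S_D$ is birational.
For $s=\lfloor D/3\rfloor$, the pair in \eqref{eq:sep} satisfies $a\leq2D/3$ and $b\leq cD/2$.
Hence $R_{a,b}\preceq S_D$ by \eqref{eq:pad} applied to $D-a$, which proves (S1).
Next, $\varepsilon(S_D)\leq D+tcD\leq25dD$, which is (S2).
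By \eqref{eq:almost}, we have $\sigma^m(S_D)\preceq R_{D,3\lfloor cD\rfloor}$, and (S3) follows from \eqref{eq:pad} applied to $4D$.
Finally, \eqref{eq:Wr} gives $\Wr(S_D)\subset S_{ND+N(q-1)/2}$, and (S4) follows from \eqref{eq:pad}.
\end{proof}

\section{Multiplicities and a zero estimate: Proof of Theorem \ref{thm:A}}
\label{sec:A}

In \S\S\ref{subsec:gap}--\ref{subsec:zero}, we fix spaces $S_D$ as in Proposition~\ref{prop:algebra}.

\subsection{Sections of high multiplicity}
\label{subsec:gap}
For $C\geq1$ and a generic point $x$, let $E_C(x)$ be the set of $y\in X_0(\Omega)$ such that
\[
\ord_xu\geq CD\ \Longrightarrow\ \ord_yu\geq C^{-1}\ord_xu
\]
for all $D\geq1$ and all nonzero $u\in(S_D)_\Omega$.
This is a closed set containing $x$, and it increases with $C$.
It is stable under $\Aut(\Omega/\bk(x))$, so its components are defined over $\ol{\bk(x)}$.
If $y\in E_C(x)$ is generic, then
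\begin{equation}
\label{eq:trans}
E_{C'}(y)\subset E_{CC'}(x)\qquad\text{and}\qquad f(y)\in E_{5C}(f(x)).
\end{equation}
The first assertion is immediate from the definition.
The second follows from (S3), after replacing $u$ by a power.

\begin{lemma}
\label{lemma:curve}
There is an integer $C_0$, depending only on $d$, such that $E_{C_0}(x)$ contains a curve through $x$.
\end{lemma}

\begin{proof}
Put $B\coloneqq201\cdot2^dd^2$ and $C_0\coloneqq4B$.
By noetherianity, finitely many elements $u_1,\dots,u_s$ suffice to define $E_{C_0}(x)$.
Take $q$ large, and replace each $u_i$ by a power so that
\[
Bq\leq\ord_xu_i\leq2Bq.
\]
Then $u_i\in(S_{D_i})_\Omega$ with $D_i\leq q/2$.
After multiplying by a nonzero element of $S_{q-D_i}$, which does not affect orders at generic points, we have $u_i\in(S_q)_\Omega$.

Let $D=3dq$ and $\rho=\lceil2^{-d}N\rceil$. Consider all Wronskians
\[
\Wr(u_iv_1,\dots,u_iv_\rho,w_{\rho+1},\dots,w_N),\qquad v_k\in(S_D)_\Omega,\quad w_k\in(S_{D+q})_\Omega.
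\]
By (S4), up to a common factor in $K^*$, they lie in $(S_{2N(D+q)})_\Omega$.
By Lemma~\ref{lemma:jets}(2) and (S2), their order at $x$ is at least
\[
\rho(B-d)q>200d^2Nq\geq\varepsilon(S_{2N(D+q)}).
\]
By fact (c), they all vanish along an irreducible curve $\Gamma\ni x$.

Let $y\in\Gamma$ be a generic point of $X$. Such points are dense in $\Gamma$, since $x$ is one of them.
By (S1), both $(S_D)_\Omega$ and $(S_{D+q})_\Omega$ surject onto $\mathcal O_y/\mathfrak m_y^{[q]}$.
If $\ord_yu_i\leq q/2$, then by Lemma~\ref{lemma:jets}(3) we can choose the $v_k$ and $w_k$ so that the $u_iv_k$ and $w_k$ form a basis of this ring.
Their Wronskian is then nonzero at $y$, a contradiction.
Hence $\ord_yu_i>q/2\geq C_0^{-1}\ord_xu_i$ for all $i$, that is, $y\in E_{C_0}(x)$.
\end{proof}

\begin{proposition}
\label{prop:gap}
There is an integer $C_*$, depending only on $d$, with the following property.
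Either there is a subfield $F\subset K$ with $\sigma(F)=F$ and $0<\trdeg_\bk F<d$, or
\begin{enumerate}[label=\emph{(S5)}]
\item $\ord_xu\leq C_*D$ for all $D\geq1$, all nonzero $u\in(S_D)_\Omega$, and all generic points $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $C_{i+1}\coloneqq5C_i^2$ and $C_*\coloneqq C_{d-1}$.
Call an irreducible closed subset of $X_0(\Omega)$ {\it good} if it contains a generic point of $X$.
Let $e(C)$ be the maximal dimension of a good component of $E_C(x)$. It does not depend on $x$.
Suppose that (S5) fails. Then $E_{C_*}(x)\neq X_0(\Omega)$, and Lemma~\ref{lemma:curve} gives
\[
1\leq e(C_0)\leq\dots\leq e(C_{d-1})\leq d-1.
\]
So there is $C$ with $e(C)=e(5C)=e(5C^2)\eqqcolon e$, and $0<e<d$.

For a generic point $y$, let $\Phi(y)$ be the union of the good $e$-dimensional components of $E_C(y)$.
Its field of definition $\bk_y\supset\bk$ is fixed by $\Aut(\Omega/\bk(y))$, so it lies in the perfect closure of $\bk(y)$.
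Hence $F(y)\coloneqq\bk(y)\cap\ol{\bk_y}$ has algebraic closure $\ol{\bk_y}$.
The construction commutes with $\Aut(\Omega/\bk)$.
Thus $F(y)$ is the image, under evaluation at $y$, of a fixed subfield $F$ which is algebraically closed in $K$.
A component of $\Phi(y)$ has dimension $e$, is defined over $\ol{F(y)}$, and contains a generic point of $X$.
Therefore $\trdeg_\bk F\geq d-e$.

Now let $Y$ be a good $e$-dimensional component of $E_{5C}(x)$, and let $y\in Y$ have transcendence degree $e$ over $\bk(x)$. Then $y$ is generic. We claim that
\begin{equation}
\label{eq:F}
F(y)=\bk(y)\cap\ol{\bk(x)}\qquad\text{and}\qquad\trdeg_\bk F=d-e.
\end{equation}
By \eqref{eq:trans}, the components of $\Phi(y)$ lie in $E_{5C^2}(x)$.
As $e(5C^2)=e$, they are components of this set, so they are defined over $\ol{\bk(x)}$.
Thus $F(y)\subset\bk(y)\cap\ol{\bk(x)}$.
The latter field has transcendence degree at most $d-e$ over $\bk$, because $\bk(y)$ has transcendence degree at least $e$ over it.
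It is therefore algebraic over $F(y)$, and \eqref{eq:F} follows.

Finally, take for $Y$ a good $e$-dimensional component of $E_C(x)$. It is also a component of $E_{5C}(x)$.
By \eqref{eq:trans}, we have $f(y)\in E_{5C}(f(x))$.
Since $\bk(f(x))=\bk(x)$ and $\bk(f(y))=\bk(y)$, the locus of $f(y)$ over $\ol{\bk(x)}$ is a good $e$-dimensional component of $E_{5C}(f(x))$.
Applying \eqref{eq:F} to $(x,y)$ and to $(f(x),f(y))$ gives $F(f(y))=F(y)$, that is, $\sigma(F)=F$.
\end{proof}

\subsection{The zero estimate}
\label{subsec:zero}
In this subsection we assume (S5). Define
\begin{equation}
\label{eq:constants}
l\coloneqq145d^2C_*,\quad r\coloneqq l^{2d},\quad P\coloneqq rd,\quad T\coloneqq P!\,(240\,d\,l\,P\,C_*)^P.
\end{equation}
These integers depend only on $d$.
Let $q$ be large, and put $D\coloneqq3dlq$.
Let $f$ act diagonally on $X^r$, and fix a generic point $x=(x_1,\dots,x_r)$ of $X^r$.
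For $y=(y_1,\dots,y_r)\in X^r(\Omega)$, consider the linear map
\[
\ev_y\colon(S_D\otimes S_D)_\Omega\longrightarrow\bigoplus_{i=1}^r\Omega^N\otimes\Omega^N,\qquad v\otimes w\longmapsto\big(j(v)(x_i)\otimes j(w)(y_i)\big)_i.
\]
It is defined for $y$ in a dense open subset of $X^r$ defined over $\bk$.
The dimension $c(y)$ of its cokernel is upper semicontinuous in $y$.

\begin{lemma}
\label{lemma:corank}
We have $c(y)=0$ for general $y\in X^r(\Omega)$, while $c(f^m(x))\geq N^2/2$ for $0\leq m\leq n_0$.
\end{lemma}

\begin{proof}
By (S1) and Lemma~\ref{lemma:collision}, the vectors $j(v)$ with $v\in(S_D)_\Omega$ can be prescribed arbitrarily at $l^d$ independent generic points.
Taking the tensor square gives surjectivity of the evaluation map at a grid of $r=l^{2d}$ points of $X\times X$, and hence at a generic $r$-tuple.
This proves the first assertion.

Suppose that $c(f^m(x))<N^2/2$.
Then the image of $\ev_{f^m(x)}$ meets the last summand in a subspace of dimension $\rho>N^2/2$.
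By (S1), the image projects onto that summand.
So there are $s_1,\dots,s_{N^2}\in(S_D\otimes S_D)_\Omega$ whose last components form a basis, and such that all other components of $s_1,\dots,s_\rho$ vanish.
Define a linear map $\jmath$ by $\jmath(v\otimes w)\coloneqq j(v)\otimes\sigma^m(j(w))$, and set
\[
\Delta\coloneqq\det\big(\jmath(s_1),\dots,\jmath(s_{N^2})\big)\in K_\Omega.
\]
Then $\Delta(x_r)\neq0$, and Lemma~\ref{lemma:jets}(1) gives $\ord_{x_i}\Delta\geq qN^2/2$ for $i<r$.
By Lemma~\ref{lemma:tensor}, $\Delta$ lies in the $\Omega$-span of
\[
\Wr(S_D)^N\cdot\sigma^m(\Wr(S_D))^N\preceq S_{12N^2D},
\]
where we used (S3) and (S4).

Put $h\coloneqq\lfloor qN^2/(2d)\rfloor\geq qN^2/(4d)$.
We have found a nonzero element of $(S_{12N^2D})_\Omega$ lying in $\mathfrak m_{x_i}^{[h]}$ for $r-1\geq(l^2-1)^d$ independent generic points.
By Lemma~\ref{lemma:collision}, some nonzero element of this space has order at least $(l^2-1)h$ at a generic point.
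Now (S5) gives $(l^2-1)h\leq12C_*N^2D$, so $l^2-1\leq144d^2C_*l$.
This contradicts the choice of $l$.
\end{proof}

\begin{proposition}
\label{prop:zero}
If \emph{(S5)} holds and $n_0\geq PT$, then the orbit $\{f^n(x):n\in\bZ\}$ is not Zariski dense in $X^r_\Omega$.
\end{proposition}

\begin{proof}
{\it Step 1. Equations for the corank loci.}
For $0\leq b<rN^2$, consider square matrices of size $rN^2$, depending on $y$, with two kinds of columns.
The first $rN^2-b$ columns have the form $\ev_y(s)$.
Each of the last $b$ columns is a vector $a\otimes j(w)(y_i)$ placed in the $i$-th summand, for some $i$, $a\in\Omega^N$ and $w\in S_D$.
Let $I_b$ be the $\Omega$-span of the determinants of these matrices.
By (S1), the columns of the second kind span the target at every generic point $y$ of $X^r$.
So at such a point,
\begin{equation}
\label{eq:minors}
I_b\text{ vanishes at }y\iff c(y)>b,\qquad\text{and}\qquad\ord_yI_b\geq q\,(c(y)-b),
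\end{equation}
the inequality being Lemma~\ref{lemma:jets}(1).

The rows split into $rN$ blocks of size $N$, with $N$ blocks for each $i$.
Within a block, every column has the form $j(w)(y_i)$ with $w\in(S_D)_\Omega$.
By Laplace expansion, $I_b$ lies in the $\Omega$-span of $(\Wr(S_D)^N)^{\otimes r}$.
Put $D_1\coloneqq10N^2D$ and $W\coloneqq S_{D_1}^{\otimes r}$.
By (S3) and (S4), there are $g_m\in\bk(X^r)^*$ with
\[
g_m\cdot(f^m)^*I_b\subset W_\Omega\qquad\text{for }0\leq m\leq n_0.
\]

Let $X'$ be the birational image of $X^r$ under $W$, namely the Segre product of $r$ copies of $X_{S_{D_1}}$.
We work on a smooth dense open set $U'\subset X^r$, defined over $\bk$, which embeds into $X'$.
We shrink it so that, for $0\leq m\leq n_0$, the $g_m$ are units on $U'$, the $f^m$ are open immersions on $U'$, and \eqref{eq:minors} holds on $f^m(U')$.
It contains all generic points of $X^r$.

{\it Step 2. A chain of closed sets.}
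Put $\beta\coloneqq\lfloor N^2/(4P)\rfloor\geq N^2/(8P)$. For $0\leq i\leq P$, define
\[
Z_i\coloneqq\{y\in U'(\Omega):c(f^m(y))>i\beta\ \text{ for all }0\leq m\leq iT\}.
\]
By Lemma~\ref{lemma:corank}, $Z_0$ is a proper closed subset, and $Z_i$ contains $f^n(x)$ for $0\leq n\leq(P-i)T$.
Let $e_i$ be the maximum of the dimensions of $Z_i$ at these points.
Then $P-1\geq e_0\geq\dots\geq e_P\geq0$, so $e_i=e_{i+1}\eqqcolon e$ for some $i$.

Choose an $e$-dimensional component $Y$ of $Z_{i+1}$ through a point $f^n(x)$ with $0\leq n\leq(P-i-1)T$.
For $0\leq a\leq T$, let $Y_a\subset U'_\Omega$ be its strict transform under $f^a$.
At all points $y\in Y_a$, we have $c(f^m(y))>(i+1)\beta$ for $0\leq m\leq iT$.
In particular, $Y_a\subset Z_i$.
Since $Y_a$ contains $f^{n+a}(x)$ and has dimension $e_i$, it is a component of $Z_i$.
By \eqref{eq:minors}, the space
\[
I\coloneqq\sum_{m=0}^{iT}g_m\cdot(f^m)^*I_{i\beta}\subset W_\Omega
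\]
has zero set $Z_i$ in $U'$, and its members vanish to order at least $q\beta$ along every $Y_a$.

{\it Step 3. Counting components.}
By (S5), we have $\dim S_{kD_1}\leq\binom{C_*kD_1+d}{d}$ for all $k$.
Hence $\deg X_{S_{D_1}}\leq(C_*D_1)^d$, and $\deg X'\leq P!\,(C_*D_1)^P$.
By (S1), $W$ separates $(D_1/3)$-jets.
Each $Y_a$ contains a generic point of $X^r$, so its closure in $X'$ has degree at least $(D_1/3)^e$ by facts (a) and (b).

Take $P-e$ general members of $I$, viewed as hyperplane sections of $X'$.
Each $Y_a$ is a proper component of their intersection, with multiplicity at least $(q\beta)^{P-e}$.
By the refined B\'ezout theorem \cite[\S12.3]{Ful98}, the degrees of the proper components, counted with multiplicity, add up to at most $\deg X'$.
Since $q\beta\geq D_1/(240\,dlP)$, the number of distinct $Y_a$ is at most
\[
\frac{P!\,(C_*D_1)^P}{(q\beta)^{P-e}(D_1/3)^e}\leq T.
\]
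So two of the $T+1$ subvarieties $Y_a$ coincide, and $Y$ has only finitely many strict transforms under the iterates of $f^{\pm1}$.
Their union contains the orbit of $x$ and has dimension $e<P$.
\end{proof}

\subsection{Bounded factors}
We say that $\varphi\in K$ has {\it bounded orbit} if there is a finite-dimensional subspace $W\subset K$ such that every $\sigma^n(\varphi)$, $n\in\bZ$, is a quotient of two elements of $W$.

\begin{lemma}
\label{lemma:power}
If the orbit $\{f^n(x):n\in\bZ\}$ of a generic point of $X^r$ is not Zariski dense in $X^r_\Omega$, then some $\varphi\in K\setminus\bk$ has bounded orbit.
\end{lemma}

\begin{proof}
There are $\bk$-linearly independent $\phi_1,\dots,\phi_s\in\bk(X^r)$ such that the equations $\sum_ia_i\phi_i(f^n(x))=0$, $n\in\bZ$, have a nonzero solution $(a_i)$ over $\Omega$, and hence over $\bk(x)\simeq\bk(X^r)$.
The space of solutions is stable under the diagonal action of $\sigma$.
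A solution of minimal support, with one entry equal to $1$, is therefore invariant.
Its entries do not all lie in $\bk$, so we get a nonconstant invariant function $\Phi$ on $X^r$.

We may assume that $\Phi$ depends on the first factor.
Choose $y\in X^{r-1}(\bk)$ such that $\varphi\coloneqq\Phi(\,\cdot\,,y)$ is defined and nonconstant.
Write $\Phi$ as a quotient of two elements of $W\otimes\bk(X^{r-1})$, where $W\subset K$ has a finite basis $(w_i)$.
Then
\[
\Phi_n\coloneqq(\sigma^n\otimes1)\Phi=(1\otimes\sigma^{-n})\Phi
\]
is also such a quotient. So the functions $w_i$ and $w_i\Phi_n$ are linearly dependent over $\bk(X^{r-1})$.
They are regular at the generic point of $X\times\{y\}$, and linear dependence is preserved under specialization.
Hence the $w_i$ and $w_i\sigma^n(\varphi)$ are linearly dependent over $\bk$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
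Let $n_0\coloneqq PT$ with $P,T$ as in \eqref{eq:constants}. Set $\delta_0\coloneqq1$ and
\[
\delta_d\coloneqq\min\{\delta_{d-1},\,2^{1/(dn_0)}-1\}.
\]
We may assume that $X$ is normal.
Since $[K:f^*K]=\lambda_d(f)\leq\lambda_1(f)^d<2$, the map $f$ is birational.
As $\lambda_1(f^{-1})=\lambda_{d-1}(f)\leq\lambda_1(f)^{d-1}$, we have $\lambda_1(f^{\pm1})<2^{1/n_0}$.
We prove by induction on $d$ that
\begin{equation}
\label{eq:bounded}
\text{some }\varphi\in K\setminus\bk\text{ has bounded orbit.}
\end{equation}
If the degrees $\deg(f^m)$, $m\in\bZ$, are bounded, this follows from Lemma~\ref{lemma:degree}.
Otherwise, we apply Propositions~\ref{prop:algebra} and~\ref{prop:gap}.
If the latter produces a subfield $F$, then Lemma~\ref{lemma:factor} allows us to apply the induction hypothesis to $F$.
If not, then (S5) holds, and \eqref{eq:bounded} follows from Proposition~\ref{prop:zero} and Lemma~\ref{lemma:power}.

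The field $\bk(\sigma^n(\varphi):n\in\bZ)$ is $\sigma$-stable.
Being a subfield of $K$, it is generated by finitely many of the $\sigma^n(\varphi)$.
By Lemma~\ref{lemma:factor}, the corresponding factor is bounded.
\end{proof}

\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}

We need two known results.
The first is Xie's semicontinuity theorem \cite[\S1.3]{Xie24}.
Consider a flat projective family with geometrically integral fibers over an integral noetherian scheme, together with a rational self-map over the base which induces a dominant rational self-map on every fiber.
Then the dynamical degrees of the fibers are lower semicontinuous in the Zariski topology.
The second is a special case of the product formula \cite{Dang20,Tru20}.
If $f$ induces the identity on the base of a fibration with geometrically integral generic fiber, then $\lambda_1(f)$ equals the first dynamical degree on that fiber.

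\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) Take $\varphi$ as in \eqref{eq:bounded}, and let $W$ be as in the definition of a bounded orbit.
Choose a finite field $\bF$ over which $X$, $f$, $\varphi$ and $W$ are defined.
By linear algebra, each $\sigma^n(\varphi)$ is a quotient of two $\bF$-rational elements of $W$.
So the orbit of $\varphi$ is finite.
Its elementary symmetric functions are invariant, and they are not all constant.

(2) Suppose that $\lambda_1(f)=1$, and let $Z$ be a positive-dimensional subvariety of period $n$.
By Lemma~\ref{lemma:degree} at a general point of $Z$, the map $f^{nm}|_Z$ is given by sections of $\deg(f^{nm})H|_Z$.
Hence $\deg(f^{nm}|_Z)\leq\deg(f^{nm})\deg Z$, and the return map is of zero entropy.
It has a first integral by (1), applied to the normalization of $Z$.

We prove the converse by induction on $d$, the case $d=1$ being trivial.
Let $\varphi$ be a first integral of $f$, and let $B$ be the curve whose function field is the algebraic closure of $\bk(\varphi)$ in $K$.
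Some iterate $f^n$ acts trivially on $B$, and the generic fiber of $X\dashrightarrow B$ is geometrically integral \cite[Lemma~7.2 and Corollary~7.3]{Bad01}.
Over a dense open subset of $B$, we thus obtain a family of birational maps $f^n|_{X_b}$ as in Xie's theorem.

For a general closed point $b$, the fiber $X_b\subset X$ meets $U_n\coloneqq\bigcap_{0\leq m<n}f^{-m}(U)$.
Use the smooth locus of $X_b\cap U_n$ as the distinguished open subset of the normalization of $X_b$.
Then its periodic subvarieties are periodic for $f$, so $f^n|_{X_b}$ is hereditarily integrable.
By induction, it is of zero entropy.
By semicontinuity, the same holds on the generic fiber, and the product formula gives $\lambda_1(f)=1$.

(3) Let $x$ be a periodic closed point.
Among the periodic subvarieties of positive dimension through $x$, choose $Z$ of minimal dimension.
Take $n$ such that $f^n$ fixes $x$ and preserves $Z$, and a first integral $\varphi$ of $f^n|_Z$.
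Let $Z'\subset Z\times\bP^1$ be the closure of the graph of $\varphi$, and choose a point $(x,t)\in Z'$.
The fiber $Z'_t\subset Z$ has pure codimension one.
Since $f^n$ is a local automorphism at $x$, it permutes the components of $Z'_t$ through $x$, so these are periodic.
By minimality, $Z$ is a curve.
A birational self-map of a curve with a first integral has finite order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reduction}]
For all but finitely many $p$, the reduction $f_p$ is birational.
By semicontinuity over an open subset of $\operatorname{Spec}\bZ$, we have $\lambda_1(f_p)=1$ for almost all $p$ if $\lambda_1(f)=1$, and $\lambda_1(f_p)>1$ for almost all $p$ otherwise.
Now apply Theorem~\ref{thm:B}(2).
\end{proof}

For Theorem~\ref{thm:C}, it is convenient to allow open and reducible varieties.

\begin{proposition}
\label{prop:Leray}
Let $X$ be a separated scheme of finite type over $\ol\bF_p$ with $\dim X\leq d$, and let $f$ be an automorphism of $X$.
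Suppose that the return map on every periodic closed subvariety of positive dimension has a first integral.
Then there is $n\geq1$ such that $((f^n)^*-1)^{\tau(d,i)}=0$ on $H^i_c(X,\bQ_\ell)$ for all $i$.
\end{proposition}

\begin{proof}
The hypothesis passes to iterates and to invariant locally closed subschemes.
We argue by induction on $d$, the case $d=0$ being clear.
We may assume that $X$ is reduced and that $f$ preserves each irreducible component.

Choose a first integral on each $d$-dimensional component.
Let $X_1$ be the open set of points which lie on exactly one component of $X$, of dimension $d$, and at which the chosen function is regular.
Then $X_1$ is invariant, and we get an invariant morphism $\varphi\colon X_1\to\bA^1$ with fibers of dimension at most $d-1$.
Let $B\subset\bA^1$ be a dense open set on which all the sheaves $\mathcal F^a\coloneqq R^a\varphi_!\bQ_\ell$ are lisse.
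Put $X_2\coloneqq\varphi^{-1}(B)$ and $Z\coloneqq X\setminus X_2$, so that $\dim Z\leq d-1$.

Apply the induction hypothesis to $Z$ and to the fiber over one closed point of $B$.
After replacing $f$ by an iterate, $(f^*-1)^{\tau(d-1,a)}$ kills $H^a_c(Z,\bQ_\ell)$ and one stalk of $\mathcal F^a|_B$, for every $a$.
As $\mathcal F^a|_B$ is lisse and $B$ is connected, it kills $\mathcal F^a|_B$.
Since $H^0_c(B,\mathcal F^a)=0$, the Leray spectral sequence gives an equivariant exact sequence
\[
H^2_c(B,\mathcal F^{i-2})\to H^i_c(X_2,\bQ_\ell)\to H^1_c(B,\mathcal F^{i-1}).
\]
We also have the exact sequence $H^i_c(X_2,\bQ_\ell)\to H^i_c(X,\bQ_\ell)\to H^i_c(Z,\bQ_\ell)$.
Hence $H^i_c(X,\bQ_\ell)$ is killed by the power of $f^*-1$ with exponent
\[
\tau(d-1,i-2)+\tau(d-1,i-1)+\tau(d-1,i)=\tau(d,i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Passing to an iterate does not change the sizes of Jordan blocks.
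So we may assume that $(f^*-1)^kH$ is numerically trivial for some $k$, where $H$ is ample.
A nonzero multiple of this class is then algebraically trivial \cite[Theorem~9.6.3]{Kle05}.
Spread out $X$, $f$, $H$ and this algebraic equivalence over a finitely generated $\bF_p$-domain.
After shrinking the base, the $\ell$-adic higher direct images are lisse, so $f^*$ has the same Jordan form on the cohomology of all geometric fibers.
We may thus assume that $X$ is defined over $\ol\bF_p$.

For a periodic subvariety $Z$ of dimension $e>0$, the number $(f^n)^*H\cdot H^{e-1}\cdot Z$ is a polynomial in $n$.
So the return map on $Z$ is of zero entropy, and it has a first integral by Theorem~\ref{thm:B}(1).
The theorem now follows from Proposition~\ref{prop:Leray}.
\end{proof}

\end{document}
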